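\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,tabularx,hyperref}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\AiD}{AI^\dagger}
\newcommand{\AiiD}{AII^\dagger}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\sG}{\mathsf G}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Fisher--Hartwig Asymptotics and Multiplicative Chaos\\
in the Non-Hermitian Threefold Way}
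\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the joint moments, with arbitrary real exponents $n_j\ge0$, of characteristic polynomials of correlated Gaussian matrices in the non-Hermitian classes $\AiD$ (complex symmetric), $A$, and $\AiiD$ (complex self-dual). The result is a Fisher--Hartwig formula with explicit Barnes constants, pair exponents $2n_in_j/\beta$ for $\beta=1,2,4$, and a power-saving error. It holds for any number of bulk space--time points at parabolic distance at least $N^{-1/2+\varepsilon}$. It justifies the replica limit on these scales and gives a multitime central limit theorem. It also yields convergence to Gaussian multiplicative chaos in the whole subcritical phase, the leading order of the maximum, and the freezing transition, both at fixed time and in space--time. For $\AiD$ and $\AiiD$ only integer moments had been evaluated in the bulk. The proof uses no eigenvalue density. It rests on an exact product representation of the polynomial through a Jack random walk, and on a Hamiltonian flow which averages out the smallest singular values.
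\end{abstract}

\section{Introduction}

Moments of characteristic polynomials are the generating functions of random-matrix theory. Integer moments are algebraic objects, accessible through Grassmann integrals and dualities. Real moments belong to the analytic theory of Fisher--Hartwig singularities, and they carry much more information. They describe the logarithm of the polynomial as a log-correlated field, and they underlie the predictions of Fyodorov, Hiary, and Keating \cite{FHK} on its extreme values and on freezing.

For non-Hermitian matrices without transposition symmetry this theory is now well developed. The Gaussian free field was found by Rider and Vir\'ag \cite{RV}, the real moments at one point by Webb and Wong \cite{WW}, and the leading order of the maximum by Lambert \cite{Lam}. Bourgade, Dubach, Hartung, and Keles \cite{BDHK} proved the multipoint formula, convergence to Gaussian multiplicative chaos, and freezing for random normal matrices. Cipolloni and Landon \cite{CL} obtained the multipoint formula and the chaos for matrices with independent entries, using Dyson Brownian motion; see \cite{CFG} for the critical case. A multitime central limit theorem for class-$A$ dynamics is due to Bourgade, Cipolloni, and Huang \cite{BCH}. For unitary Brownian motion, space--time Fisher--Hartwig asymptotics were proved in \cite{BF}.

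These works concern only one of the three non-Hermitian bulk classes identified in \cite{HKKU}. In the other two, $\AiD$ and $\AiiD$, the eigenvalue density is a Calogero scattering state rather than a Coulomb gas \cite{XCR}. Their characteristic polynomials have been studied through integer moments \cite{AAKP,KKR,For} and replica continuation \cite{CXLR}. Fyodorov \cite{Fyo} recently analysed the generating function
\[
 \E\,|P(z_1;X_1)|^{2n}|P(z_2;X_2)|^{2n}
\]
for two correlated matrices, at microscopic separation and for positive integer $n$. He identified the passage to non-integer $n$ as the main step lacking a proof. He also pointed out that the mesoscopic theory of \cite{BCH} does not cover the transposition classes.

Here we evaluate this generating function for real exponents, for any number of points, and on every scale polynomially larger than the microscopic one. The contributions are:
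(i) an exact finite-$N$ representation of $|P(z;X)|^2$ as a mixture of products of independent gamma variables;
(ii) the space--time Fisher--Hartwig formula;
(iii) the replica limit and the multitime central limit theorem on these scales;
(iv) convergence to multiplicative chaos; and
(v) the maximum and the freezing transition.
To our knowledge (ii)--(v) are new in classes $\AiD$ and $\AiiD$ even for a single matrix. Class $A$ is carried along because the proof is the same. Its equal-time statements and its central limit theorem are known from the works above.

\subsection{Logical status of the results}

No analytic continuation in $n$ is used anywhere.

\begin{center}\small
\begin{tabularx}{\textwidth}{p{44mm}p{30mm}X}
\toprule
object & status & quoted input\\
\midrule
product representation & exact at finite $N$ & two identities for Jack polynomials, stated in \eqref{eq:FK}\\
resolvent estimates & proved here & none; the method of characteristics follows \cite{CES,BCH}\\
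Fisher--Hartwig formula & proved here & none beyond the above\\
chaos, maximum, freezing & proved here & Shamov's approximation theorem; the barrier method follows \cite{Ber}\\
\bottomrule
\end{tabularx}
\end{center}

\subsection{What is different about real exponents?}

The polynomial is approximately log-normal, and a log-normal law is not determined by its integer moments. One must therefore deal directly with the smallest singular values of $X-z$. They contribute a non-Gaussian factor, which we have to compute and also to decouple from the other points.

We compute it in Section~\ref{sec:one}. There the hard edge becomes a frozen region of a discrete particle system, and the Barnes constant is the contribution of particles which never move. We decouple it in Section~\ref{sec:fact}. Rotating the phases of the small singular values of one matrix is a Hamiltonian flow. This flow preserves the modulus of the determinant exactly and the joint Gaussian law approximately. Averaging over it removes the singular part of the interaction between two points.

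\section{The three Gaussian ensembles and space--time variables}

\subsection{Ensembles}

We use the normalization of \cite{Fyo} and label $\AiD,A,\AiiD$ by $\beta=1,2,4$. Put
\[
 \theta=\beta/2,\qquad b=2/\beta .
\]
The matrix size is $M=N$ for $\beta=1,2$ and $M=2N$ for $\beta=4$. Let $Z^\sharp=Z^T$ for $\beta=1$, and $Z^\sharp=\mathbb JZ^T\mathbb J^{-1}$ for $\beta=4$, with $\mathbb J$ the standard symplectic matrix. The space $\cM$ consists of all complex $M\times M$ matrices if $\beta=2$, and of those with $Z=Z^\sharp$ otherwise. Write
\[
 \av Z=M^{-1}\Tr Z,\qquad (Z,Z')=N\av{ZZ'^\dagger}.
\]
We keep the factor $M^{-1}$ for $2M\times2M$ block matrices as well.

The Gaussian matrix $X\in\cM$ has density proportional to $e^{-\theta N(X,X)}$. For a fixed $M\times M$ matrix $Z$,
\begin{equation}\label{eq:cov}
 \E XZX^\dagger=\E X^\dagger ZX=\av Z+\frac{\epsilon_\beta}{M}Z^\sharp,\qquad \E XZX=0,
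\end{equation}
where $\epsilon_1=1$, $\epsilon_2=0$, $\epsilon_4=-1$. The polynomial $P(z;X)$ is $\det(z-X)$ for $\beta=1,2$ and its monic polynomial square root for $\beta=4$. Thus Kramers doublets are counted once. Every element of $\cM$ can be made diagonal and nonnegative by a unitary map of $\cM$ which preserves singular values.

\subsection{Correlated copies}

Let $(\alpha_{ij})$ be a positive semidefinite matrix with unit diagonal. A \emph{correlated family} $X_1,\dots,X_k$ is a circular Gaussian family whose orthonormal coordinates satisfy
$\E x_{i,a}\bar x_{j,a'}=\alpha_{ij}\delta_{aa'}/(\theta N)$.
The case $\alpha_{ij}=1$ describes one matrix observed at several spectral points. The stationary Ornstein--Uhlenbeck process $X(t)$ corresponds to $\alpha_{ij}=e^{-|t_i-t_j|/2}$.

All spectral points lie in a fixed disk $|z|\le r_0<1$. Set $\chi_j=1-|z_j|^2$ and
\begin{equation}\label{eq:D}
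 D_{ij}=|1-\alpha_{ij}\bar z_iz_j|^2-|\alpha_{ij}|^2\chi_i\chi_j .
\end{equation}
At equal times $D_{ij}=|z_i-z_j|^2$. For nearby space--time points $D_{ij}\sim|z_i-z_j|^2+\chi_i|t_i-t_j|$, so that $ND_{ij}$ is the variable $s$ of \cite{Fyo}.

\subsection{Notation used throughout}

For $Y=X-z$ and $\eta\ge0$ we use
\begin{align*}
 &R=(YY^\dagger+\eta^2)^{-1},\qquad \widetilde R=(Y^\dagger Y+\eta^2)^{-1},\qquad Q=Y^\dagger R,\\
 &L_\eta=N\av{\log(YY^\dagger+\eta^2)},\qquad q=\eta\av R=\eta\av{\widetilde R}.
\end{align*}
Then $L_0=\log|P(z;X)|^2$. The function $L_\eta$ is plurisubharmonic on $\cM$, with gradient $2Q^\dagger\in\cM$. Let $m>0$ and $u$ be defined by
\[
 u=\frac{m}{\eta+m}=\frac1{|z|^2+(\eta+m)^2}.
\]
For $0\le\eta\le1$ these are smooth functions of $(z,\eta)$, with $m\asymp1$, $1-u\asymp\eta$, and $m^2+|z|^2u^2=u$. For two sets of parameters we extend \eqref{eq:D} by
\begin{equation}\label{eq:Deta}
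 D=|1-\alpha w|^2-|\alpha|^2m_1^2m_2^2,\qquad w=\bar z_1z_2u_1u_2 .
\end{equation}
Multiplying $X_2$ and $z_2$ by a common phase makes $\alpha\in[0,1]$, and then
\begin{equation}\label{eq:Dsize}
 D\asymp1-\alpha+\eta_1+\eta_2+|z_1-z_2|^2 .
\end{equation}
To see this, factor the difference of squares. The factor $|1-\alpha w|+\alpha m_1m_2$ is of order one. With $v_j=(z_ju_j,m_j)\in\mathbb R^3$, the other factor is $1-\alpha v_1\cdot v_2$ plus a nonnegative term $O(|v_1-v_2|^2)$. Finally $2(1-v_1\cdot v_2)=2-u_1-u_2+|v_1-v_2|^2$.

Constants $c,C>0$ depend only on fixed parameters. We write $U\prec V$ if for every $\xi>0$ there is $c>0$ such that $\Prob(|U|>N^\xi V)\le e^{-N^c}$ for large $N$. An event is \emph{negligible} if its probability is $O(N^{-p})$ for every $p$.

\section{Main results: one formula, several observables}

\subsection{The Fisher--Hartwig formula}

With $\sG$ the Barnes function, define
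\begin{equation}\label{eq:const}
\begin{gathered}
 C_1(n)=\frac{(2\pi)^n\,2^{-n^2-n/2}\,\sG(\frac32)}{\sG(1+n)\,\sG(\frac32+n)},\qquad
 C_2(n)=\frac{(2\pi)^{n/2}}{\sG(1+n)},\\
 C_4(n)=\frac{(2\pi)^{n/2}\,\sG(\frac12)}{\sG(\frac{1+n}2)\,\sG(1+\frac n2)} .
\end{gathered}
\end{equation}

\begin{theorem}\label{thm:FH}
Fix $k\ge1$, $r_0<1$, $\varepsilon>0$, and $n_*<\infty$. There is $c>0$ such that the following holds uniformly over correlated families, points $|z_j|\le r_0$, and real exponents $n_j\in[0,n_*]$. If $D_{ij}\ge N^{-1+\varepsilon}$ for all $i\ne j$, then
\begin{equation}\label{eq:FH}
\boxed{\begin{aligned}
 \E\prod_{j=1}^k|P(z_j;X_j)|^{2n_j}
 ={}&\prod_{j=1}^kC_\beta(n_j)\,e^{-n_jN\chi_j}N^{n_j^2/\beta}(N\chi_j^2)^{n_j(1/\beta-1/2)}\\
 &\times\prod_{i<j}D_{ij}^{-2n_in_j/\beta}\,\bigl[1+O(N^{-c})\bigr].
\end{aligned}}
\end{equation}
\end{theorem}

For integer $n$ the powers of $\chi$ agree with \cite[Proposition~3.1]{For}. The constants can be checked against the compact-group integrals of \cite{Fyo}. For $n=1$ and $s\to\infty$, these behave as $6e^{s/2}s^{-2}$ in class $\AiD$ and as $e^{s/2}(\pi s)^{-1/2}$ in class $\AiiD$. Formula \eqref{eq:FH} gives the same powers of $s$, with coefficients $C_1(1)^2/C_1(2)=6$ and $C_4(1)^2/C_4(2)=\pi^{-1/2}$.

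\subsection{The replica limit and linear statistics}

\begin{corollary}\label{cor:clt}
(a) Under the hypotheses of Theorem~\ref{thm:FH}, the joint cumulant of the $k$ variables $\log|P(z_j;X_j)|^2$ is $-\frac2\beta\log D_{12}+O(N^{-c})$ if $k=2$, and $O(N^{-c})$ if $k\ge3$.

(b) Let $|z_0|<1$ and $0<\gamma<\frac12$. For real $f\in C_c^\infty(\C)$ put $S(f,\tau)=\sum_\lambda f(N^\gamma(\lambda-z_0))$, summed over the zeros of $P(\cdot\,;X(N^{-2\gamma}\tau))$. The centred variables $S(f,\tau)$ converge jointly to a Gaussian family with covariance
\[
 -\frac1{8\pi^2\beta}\iint\Delta f(\omega)\Delta f'(\omega')\log\bigl(|\omega-\omega'|^2+\chi_0|\tau-\tau'|\bigr)\dd^2\omega\dd^2\omega' .
\]
\end{corollary}

Part (a) says that differentiation at zero replica number commutes with $N\to\infty$ on these scales. The factor $2/\beta$ is the long-range coefficient predicted in \cite{Fyo}.

\subsection{Chaos, maximum, and freezing}

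Let $p=(z,t)$ range over $\mathcal E=\{|z|\le r_0\}\times[0,1]$. Write $L_0(p)=\log|P(z;X(t))|^2$, and let $D(p,p')$ be given by \eqref{eq:D}. Consider a finite measure $\nu$ on $\mathcal E$ such that, for some $d>0$,
\begin{equation}\label{eq:frost}
 \nu\{p':D(p,p')\le\eta\}\le C\eta^d\qquad(p\in\mathcal E,\ \eta>0).
\end{equation}
Area measure at a fixed time has $d=1$, and space--time volume has $d=2$.

\begin{theorem}\label{thm:gmc}
Let $\mathfrak h$ be the centred Gaussian field with covariance $-\frac2\beta\log D(p,p')$. For $0<n<\sqrt{\beta d}$,
\[
 \frac{|P(z;X(t))|^{2n}}{\E|P(z;X(t))|^{2n}}\,\nu(\mathrm dp)\ \longrightarrow\ e^{n\mathfrak h-\frac12n^2\E\mathfrak h^2}\,\nu(\mathrm dp)
\]
in law for the weak topology. The limit is the subcritical Gaussian multiplicative chaos of $n\mathfrak h$ with expectation $\nu$.
\end{theorem}

\begin{theorem}\label{thm:max}
Let $\nu$ be area measure at time zero ($d=1$) or volume on $\mathcal E$ ($d=2$), and let $W=L_0-\E L_0$. Then, in probability,
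\[
 \frac{\max_{\operatorname{supp}\nu}W}{\log N}\to2\sqrt{d/\beta},\qquad
 \frac{\log\int e^{nW}\dd\nu}{\log N}\to
 \begin{cases}n^2/\beta,&0\le n\le\sqrt{\beta d},\\ 2n\sqrt{d/\beta}-d,&n\ge\sqrt{\beta d}.\end{cases}
\]
\end{theorem}

\section{An exact product representation and the one-point moments}\label{sec:one}

\subsection{The Jack random walk}

For a partition $\kappa$ with at most $N$ parts put $\ell_i=\kappa_i+\theta(N-i)$, and define
\[
 r_i(\ell)=\prod_{j\ne i}\frac{\ell_i-\ell_j+\theta}{\ell_i-\ell_j},\qquad
 f_n(\ell)=\prod_{i=1}^N\frac{\Gamma(\ell_i+1+n)}{\Gamma(\ell_i+1)} .
\]
Let $\ell(x)$, $x\ge0$, be the Markov chain started from $\kappa=0$ in which $\ell_i$ increases by one at rate $r_i$. Denote its generator by $\cL$. This is the walk of Gorin and Shkolnikov \cite{GS}, whose global asymptotics were studied in \cite{Hua}. Partial fractions give
\begin{equation}\label{eq:Pi}
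 \Pi(y):=\prod_{j}\Bigl(1-\frac\theta{\ell_j+y}\Bigr)=1-\theta\sum_i\frac{r_i}{\ell_i+y},\qquad \sum_ir_i=N .
\end{equation}

\begin{proposition}[Exact product representation]\label{prop:exact}
Let $x_*=\theta N|z|^2$. Then $(\theta N)^N|P(z;X)|^2$ has the law of a product of $N$ variables which, given $\ell(x_*)$, are independent standard gamma variables with shapes $\ell_i(x_*)+1$.
\end{proposition}

\begin{proof}
The space $\cM$ is the complexification of a simple Euclidean Jordan algebra of rank $N$ and Peirce constant $\beta$. Its trace is $\tr Z=(Z,1)$ and its determinant is $\delta(Z)=(-1)^NP(0;Z)$. Let $\mathrm d\gamma\propto e^{-(Z,Z)}\mathrm dZ$ be a probability measure.

We quote the following facts \cite[Chapters~VII, X, XI]{FK}, \cite{Zh}. Polynomials on $\cM$ split into spaces $\mathcal P_\kappa$, which are orthogonal for every weight depending only on singular values. The Jack polynomial $\phi_\kappa$ of the eigenvalues, with parameter $1/\theta$ and $\phi_\kappa(1)=1$, belongs to $\mathcal P_\kappa$. Moreover,
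\begin{equation}\label{eq:FK}
 \int|\delta|^{2n}|\phi_\kappa|^2\dd\gamma=f_n(\ell)\int|\phi_\kappa|^2\dd\gamma,\qquad
 \tr Z\,\phi_\kappa=\sum_ir_i(\ell)\,\phi_{\kappa+e_i}.
\end{equation}
The first identity is the gamma integral of the symmetric cone in polar coordinates. The second is the Pieri rule.

Write $e^{\tr Z}=\sum_\kappa c_\kappa\phi_\kappa$. By the Pieri rule, the law of the chain at time $x$ is $e^{-Nx}x^{|\kappa|}c_\kappa$. For $\zeta>0$, the function $e^{\zeta\tr Z}$ is the reproducing kernel of the holomorphic functions in $L^2(\gamma)$ at the point $\zeta1$. The squared norm of its $\mathcal P_\kappa$ component is therefore the value of that component at $\zeta1$, namely $\zeta^{2|\kappa|}c_\kappa$. Taking $\zeta^2=x_*$ and shifting the Gaussian,
\[
 (\theta N)^{nN}\E|P(z;X)|^{2n}=e^{-N\zeta^2}\int|\delta|^{2n}|e^{\zeta\tr Z}|^2\dd\gamma=\E f_n(\ell(x_*)).
\]
This holds for all real $n\ge0$, and so it identifies the law.
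\end{proof}

\subsection{The frozen region}

\begin{lemma}\label{lem:walk}
Outside a negligible event,
\[
 \int_0^{x_*}\Pi(1)\dd x=-(1-\theta)\log\chi+O(N^{-1/5}),\qquad \chi=1-|z|^2.
\]
\end{lemma}

\begin{proof}
Let $S_k=\sum_ir_i(\ell_i+\theta)^{-k}$. While $\ell_N=0$, define
\[
 g=\frac1\theta\prod_{j<N}\frac{\ell_j}{\ell_j+\theta},\qquad
 v=\frac1\theta-\sum_{j<N}\Bigl(\frac1{\ell_j}-\frac1{\ell_j+\theta}\Bigr).
\]
Both start from $1/(\theta N)$. We have $\Pi(\theta)=0$, $\Pi'(\theta)=g$, and $\Pi''(\theta)=-2gv$. Hence \eqref{eq:Pi} gives
\begin{equation}\label{eq:S}
 \theta S_2=g,\qquad\theta S_3=gv,\qquad \Pi(1)=(1-\theta)g\,[1+O(v)] .
\end{equation}
A jump from position $l\ge\theta$ increases $v$ by an amount $\asymp(l+\theta)^{-3}$. It increases $\log g$ by $\theta(l+\theta)^{-2}+O((l+\theta)^{-3})$.

Suppose that exactly $\mu$ particles have not moved; they are the lowest ones. Then $v\gtrsim N^{-1}+\sum_{\mu\le j<N}j^{-3}\gtrsim\mu^{-2}$. Only particles with $\ell_i+\theta\ge\theta\mu$ can jump, so each jump of $v$ is $O(v^{3/2})$.

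Let $\tau$ be the first time at which $v>N^{-1/2}$ or $g>2/(\theta N(1-r_0^2))$. Up to $\tau$ we have $\mu\gtrsim N^{1/4}$, and in particular $\ell_N=0$. Before $\tau$, \eqref{eq:S} gives
\[
 \cL v^p\le C_pv^{p-1}S_3\le C_pv^p/N .
\]
Thus $\E v(\tau\wedge x_*)^p\le C_pN^{-p}$ for every $p$, and $v$ crosses its threshold with negligible probability.

Also $\cL\log g=g[1+O(v)]$. The squared jumps of $\log g$ up to $\tau$ sum to $O(v)=O(N^{-1/2})$. By the Burkholder--Davis--Gundy inequality, the martingale part of $\log g$ is $O(N^{-1/5})$ outside a negligible event. With $I(x)=\int_0^xg$, we obtain up to $\tau\wedge x_*$
\[
 I'=g=\frac{e^I}{\theta N}[1+O(N^{-1/5})],\qquad\text{so}\qquad e^{-I}=1-\frac x{\theta N}+O(N^{-1/5}).
\]
Therefore $g$ stays below its threshold and $\tau>x_*$. Now integrate the last identity in \eqref{eq:S}.
\end{proof}

\begin{proposition}\label{prop:one}
Theorem~\ref{thm:FH} holds for $k=1$. Moreover, $\E L_0$ is a $2N$-Lipschitz function of $|z|^2$, and
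\begin{equation}\label{eq:mean}
 \E L_0=-N\chi+\Bigl(\frac1\beta-\frac12\Bigr)\log N+O(1),\qquad \|L_0-\E L_0\|_{L^p}\le C_p\log N .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:Pi}, $\cL f_n=nb(1-\Pi(1))f_n$. Consequently
\[
 \mathsf M_x=f_n(\ell(x))\exp\Bigl(-nbx+nb\int_0^x\Pi(1)\Bigr)
\]
is a martingale. Stop it at $\tau\wedge x_*$, with $\tau$ as in the preceding proof. Up to that time the integral in the exponent is bounded.

We need to discard the exceptional event. Let
\[
 \tilde f=\prod_i\frac{\Gamma(\ell_i+2+2n)}{\Gamma(\ell_i+2)} .
\]
Log-convexity of $\Gamma$ gives $f_n^2\le\tilde f$, and at time zero $\tilde f\le N^Cf_n^2$. Since $\theta\le2$, we have $\Pi(2)\ge0$. Thus $\cL\tilde f=2nb(1-\Pi(2))\tilde f\le2nb\tilde f$, and $\tilde fe^{-2nbx}$ is a supermartingale. It follows that $f_ne^{-nbx}$ has $L^2$ norm at most $N^Cf_n(\ell(0))$ at every bounded stopping time. By Cauchy--Schwarz, negligible events contribute neither to $\E\mathsf M_{\tau\wedge x_*}$ nor to $\E f_n(\ell(x_*))$ at the required precision. Lemma~\ref{lem:walk} now gives
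\[
 \E f_n(\ell(x_*))=f_n(\ell(0))\,e^{nN|z|^2}\chi^{n(b-1)}[1+O(N^{-1/5})].
\]
The factor $f_n(\ell(0))$ is evaluated in Appendix~\ref{app}, and this proves \eqref{eq:FH} for $k=1$.

Let $\Psi=\sum_i(\Gamma'/\Gamma)(\ell_i+1)$. Then $\E(L_0\mid\ell)=\Psi-N\log(\theta N)$ and $\cL\Psi=b(1-\Pi(1))$, with $|\Pi(1)|\le1$. This proves the Lipschitz bound. Together with Lemma~\ref{lem:walk} and Stirling's formula it gives the mean. The squared jumps of $\Psi$ sum to at most $C\sum_i(\ell_i(0)+1)^{-1}\lesssim\log N$. Given $\ell$, the centred logarithms of the gamma variables are independent, with $L^p$ norms $O((\ell_i+1)^{-1/2})$. These two facts and Lemma~\ref{lem:walk} give the moment bound.
\end{proof}

\section{Resolvent estimates along the matrix flow}

Introduce the Hermitization and its resolvent,
\[
 H=\begin{pmatrix}0&Y\\Y^\dagger&0\end{pmatrix},\qquad
 G=(H-i\eta)^{-1}=\begin{pmatrix}i\eta R&Q^\dagger\\Q&i\eta\widetilde R\end{pmatrix}.
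\]
Both $|G|=(H^2+\eta^2)^{-1/2}$ and $\Im G=\eta|G|^2$ commute with the block projections $E_1,E_2$.

\begin{proposition}\label{prop:ll}
Fix $\delta>0$. Let $X_1,X_2$ have correlation $\alpha\in[0,1]$, and let $N^{-1+\delta}\le\eta,\eta_1,\eta_2\le1$. Uniformly in these parameters:
\begin{itemize}
\item[(a)] $q-m\prec(N\eta)^{-1}$;
\item[(b)] $\av{|G_1||G_2|}\prec D^{-1}$, and $2\Re\av{Q_1Q_2^\dagger}+\partial_\alpha\log D\prec N^{-\delta/2}D^{-1}$;
\item[(c)] $\eta^2\av{R\widetilde R}\prec1$ for $\eta=N^{-5/9}$.
\end{itemize}
\end{proposition}

The proof adapts the flow argument of \cite{CES,BCH} to the covariance \eqref{eq:cov}. Part (c) is a weak analogue of the singular-vector overlap bound of \cite{CEHS}.

\subsection{One resolvent}

Realize each $X_j$ as the value at $t=1$ of a Brownian motion in $\cM$ started from zero. Keep $z_j$ fixed, and replace $\eta_j$ by $\eta_j(t)=\eta_j+(1-t)m_j$, where $m_j=m(z_j,\eta_j)$. It\^o's formula and \eqref{eq:cov} give
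\begin{equation}\label{eq:dG}
 \mathrm dG=-G\,\mathrm dH\,G+i(q-m)G^2\dd t+M^{-1}GG^\tau G\dd t .
\end{equation}
Here $Z^\tau=\epsilon_\beta\operatorname{diag}(Z_{22}^\sharp,Z_{11}^\sharp)$. This map does not increase the operator norm or the Hilbert--Schmidt norm.

Below, $\xi>0$ is small compared with $\delta$. A continuous martingale with bracket at most $\sigma^2$ stays below $N^\xi\sigma$ with probability $1-e^{-N^c}$. All quantities have polynomial Lipschitz bounds in the parameters, so a grid makes such estimates uniform in $t$ and $z$.

At $t=0$ we have $q=m$. Taking the trace of \eqref{eq:dG},
\[
 \mathrm dq=\mathrm d\mathfrak m+\tfrac12(q-m)\av{G^2}\dd t+O\Bigl(\frac q{N\eta(t)^2}\Bigr)\dd t,\qquad
 \frac{\mathrm d[\mathfrak m]}{\mathrm dt}\lesssim\frac q{N^2\eta(t)^3},
\]
where $\mathfrak m$ is a martingale and $\frac12|\av{G^2}|\le q/\eta(t)$. Stop when $|q-m|$ reaches $N^{2\xi}/(N\eta(t))$. Until then, the martingale and the integrated error are $O(N^\xi/(N\eta(t)))$, and
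\[
 \exp\int_s^t\frac{q}{\eta}\lesssim\frac{\eta(s)}{\eta(t)} .
\]
Gr\"onwall's inequality gives $|q-m|\lesssim N^\xi\log N/(N\eta(t))$. The threshold is not reached, and (a) holds along the whole flow.

\subsection{Two resolvents}

Let $A,B$ be fixed matrices of norm at most one. Put $B_1=G_1AG_2BG_1$ and $B_2=G_2BG_1AG_2$. From \eqref{eq:cov} and \eqref{eq:dG},
\begin{equation}\label{eq:ito2}
 \mathrm d\av{G_1AG_2B}=\alpha\sum_{a\ne a'}\av{G_1AG_2E_a}\av{G_1E_{a'}G_2B}\dd t+\mathrm d\mathfrak m+\mathfrak e\dd t,
\end{equation}
where, with $\|\cdot\|_1$ the trace norm,
\begin{align*}
 \mathrm d[\mathfrak m]/\mathrm dt&\lesssim N^{-3}\bigl(\|B_1\|_\HS^2+\|B_2\|_\HS^2\bigr),\\
 |\mathfrak e|&\lesssim\frac1N\sum_j\Bigl(|q_j-m_j|+\frac1{N\eta_j(t)}\Bigr)\|B_j\|_1+\frac{\|G_1AG_2\|_\HS\|G_2BG_1\|_\HS}{N^2}.
\end{align*}

Set $T_{aa'}=\av{G_1E_aG_2E_{a'}}$, so that $T_{12}=\overline{T_{21}}=\av{Q_1Q_2^\dagger}$. The main drift of the matrix $T$ is $\alpha T\sigma T$, where $\sigma$ is the first Pauli matrix. The deterministic solution is
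\[
 T^0_t=T_0(1-t\alpha\sigma T_0)^{-1},\qquad
 T_0=\begin{pmatrix}-m_1m_2&w\\\bar w&-m_1m_2\end{pmatrix}.
\]
The determinant $\Delta_t=\det(1-t\alpha\sigma T_0)$ is \eqref{eq:Deta} with correlation $t\alpha$. Therefore
\[
 \Delta_t\asymp D+1-t,\qquad\|T^0_t\|\lesssim\Delta_t^{-1},\qquad\Tr\sigma T^0_1=-\partial_\alpha\log D .
\]
The equation linearized about $T^0$ has left propagator $1+(t-s)\alpha T_t^0\sigma$ and right propagator $1+(t-s)\alpha\sigma T_t^0$. Each has norm $O(\Delta_s/\Delta_t)$.

Write $\eta_t=\min_j\eta_j(t)\lesssim\Delta_t$ and $K_t=N\eta_t$. Call $t$ \emph{early} if $1-t\ge D$, and \emph{late} otherwise. At early times $\Delta_t\asymp\eta_t$, and at late times $\Delta_t\asymp D$. Let $\psi_t=K_t^{-1}$ at early times and $\psi_t=K_t^{-1/2}$ at late times.

Run the flow simultaneously for the $O(\log^2N)$ pairs of terminal values $(2^k\eta_1\wedge1,\,2^l\eta_2\wedge1)$, $k,l\ge0$. Stop when, for one of them, $\Delta_t\|T_t-T_t^0\|$ reaches $N^{2\xi}\psi_t$ or $|q_j-m_j|$ reaches $N^\xi/(N\eta_j(t))$. Before stopping,
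\[
 \av{\Im G_1\Im G_2}=-T_{11}-T_{22}\lesssim\Delta_t^{-1}.
\]
As functions of $H$, we have $|G|\lesssim1+\sum_l\Im G^{(l)}$, the sum running over the terminal values at least as large as that of $G$. Since $\Delta_t$ increases with the terminal values, up to a constant, we obtain
\begin{equation}\label{eq:abs}
 \av{\Im G_1|G_2|}+\av{|G_1|\Im G_2}\lesssim\frac{\log N}{\Delta_t},\qquad
 \av{|G_1||G_2|}\lesssim\frac{\log^2N}{\Delta_t}.
\end{equation}
For block projections $A,B$, this yields
\[
 \|G_1AG_2\|_\HS^2\lesssim\frac N{\eta_t^2\Delta_t},\qquad
 \|B_1\|_1\le\bigl\||G_1||G_2|^{1/2}\bigr\|_\HS^2\lesssim\frac{N\log N}{\eta_t\Delta_t},
\]
and the same bounds with the indices exchanged. Estimate $\|B_1\|_\HS$ either by $\eta_t^{-1}\|G_1AG_2\|_\HS$ or by $\|B_1\|_1$. Then
\[
 |\mathfrak e|\lesssim\frac{N^\xi\log N}{N\eta_t^2\Delta_t},\qquad
 \frac{\mathrm d[\mathfrak m]}{\mathrm dt}\lesssim\min\Bigl\{\frac1{N^2\eta_t^4\Delta_t},\frac{\log^2N}{N\eta_t^2\Delta_t^2}\Bigr\}.
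\]
Duhamel's formula gives, with probability $1-e^{-N^c}$,
\[
 \Delta_t\|T_t-T_t^0\|\lesssim\frac1{\Delta_t}\Bigl\{\int_0^t\Delta_s^2|\mathfrak e|\dd s+N^{4\xi}\int_0^t\psi_s^2\dd s+N^\xi\Bigl(\int_0^t\Delta_s^4\dd[\mathfrak m]\Bigr)^{1/2}\Bigr\}.
\]
Since $\Delta_s\lesssim\Delta_t+\eta_s$, the first term is $O(N^\xi\log^2N/K_t)$. The second is $O(N^{4\xi}\psi_t^2\log N)$. In the third, use the first bracket bound for early $s$ and the second for late $s$; the result is $O(N^\xi\psi_t\log N)$. The sum is $o(N^{2\xi}\psi_t)$, so the flow is not stopped. At $t=1$ this and \eqref{eq:abs} prove (b).

\subsection{Left and right singular vectors}

For (c), take $G_1=G_2=G$, and let $A=B^\dagger$ have the identity in its upper right block and zeros elsewhere. Then
\[
 U:=\eta(t)^2\av{R\widetilde R}=-\av{GAGA^\dagger},\qquad\|GAG\|_\HS^2=MU/\eta(t)^2,\qquad U(0)\le1 .
\]
Each factor in the main drift of \eqref{eq:ito2} has modulus $|\partial_zq|$, where the derivative is taken at fixed $\eta(t)$.

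Write $K=N\eta(t)$. For $z'$ near $z$, the functions $\eta(t)$ attached to $z$ and $z'$ differ by $O((1-t)|z-z'|)$, while $|\partial_\eta q|\le q/\eta$. Hence (a) gives
\[
 q(z',\eta(t))-m\prec K^{-1}+|z-z'| .
\]
Third derivatives of $q$ in $z$ are $O(q\,\eta(t)^{-3})$. A symmetric difference quotient with step $\eta(t)K^{-1/3}$ therefore gives
\[
 \partial_zq\prec1+K^{-2/3}/\eta(t).
\]
For $\eta=N^{-5/9}$, the integrated main drift is $\prec1+N^{-4/3}\eta^{-7/3}\le2$.

For the remaining terms use $\|B_j\|_\HS^2\lesssim NU\eta(t)^{-4}$ and $\|B_j\|_1\lesssim NU^{1/2}\eta(t)^{-3/2}$. As long as $U\le N^\xi$, the total bracket is $\prec N^\xi N^{-2}\eta^{-3}=N^{\xi-1/3}$. The integral of $|\mathfrak e|$ is $\prec N^\xi N^{-1}\eta^{-3/2}=N^{\xi-1/6}$. Thus $U$ does not reach $N^\xi$, and Proposition~\ref{prop:ll} is proved.

\section{Correlated copies and the removal of the hard edge}\label{sec:fact}

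We prove the factorization in a form which also allows smoothed fields, since these are needed for the chaos. Fix $0<\varepsilon\le1$.

\subsection{Smoothed fields}

Let $\varphi$ be a smooth function equal to the identity on $[-\log^3N,\log^3N]$, with $|\varphi|\le2\log^3N$ and $|\varphi'|\le1$. For $N^{-1+\varepsilon}\le\eta\le1$ define
\[
 W_\eta=L_\eta-\E L_\eta,\qquad h_\eta=\varphi(W_\eta).
\]
Let $v_\eta=-b\log D$, where $D$ is evaluated at two identical points $(z,\eta)$ with $\alpha=1$.

\begin{lemma}\label{lem:reg}
The event $|W_\eta|>\log^3N$ is negligible. For bounded real $n$,
\[
 \E e^{nh_\eta}=e^{n^2v_\eta/2}[1+O(N^{-c})].
\]
\end{lemma}

\begin{proof}
Let $X_\alpha=\alpha X+\sqrt{1-\alpha^2}X'$, with $X'$ an independent copy of $X$. The Gaussian covariance identity reads
\[
 \E W_\eta f(W_\eta)=\E f'(W_\eta)\Theta,\qquad
 \Theta=2b\int_0^1\Re\av{Q(X)Q(X_\alpha)^\dagger}\dd\alpha .
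\]
Take $p=\lceil\log^4N\rceil$. By Proposition~\ref{prop:ll}(b) and $\|Q\|\le1/\eta$, we have $\|\Theta-v_\eta\|_{L^p}\le N^{-c}$. The choice $f(x)=x^{2p-1}$ and H\"older's inequality give
\[
 \|W_\eta\|_{L^{2p}}^2\le2p\|\Theta\|_{L^p}\lesssim p\log N .
\]
Hence $\Prob(|W_\eta|>\log^3N)\le e^{-p}$.

Let $\E_n$ be the expectation tilted by $e^{nh_\eta}$. Its density is at most $e^{C\log^3N}=e^{o(p)}$. Thus both bounds persist under $\E_n$, up to constants in the first and a change of $e^{-p}$ to $e^{-p/2}$ in the second. Taking $f=e^{n\varphi}$, we find
\[
 \partial_n\log\E e^{nh_\eta}=\E_nW_\eta+O(N^{-1})=n\,\E_n\varphi'(W_\eta)\Theta+O(N^{-1})=nv_\eta+O(N^{-c}).
\]
Integration in $n$ finishes the proof.
\end{proof}

\begin{proposition}[Factorization]\label{prop:fact}
Consider a correlated family with points $z_1,\dots,z_k$. Let each index $j$ be of one of two types:
\begin{itemize}
\item \emph{singular}: $\eta_j=0$, $\Lambda_j=L_0(X_j-z_j)$, and $0\le n_j\le n_*$;
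\item \emph{smooth}: $N^{-1+\varepsilon}\le\eta_j\le1$, $\Lambda_j=h_{\eta_j}(X_j-z_j)$, and $|n_j|\le n_*$.
\end{itemize}
Define $D_{ij}$ by \eqref{eq:Deta}, and assume $D_{ij}\ge N^{-1+\varepsilon}$ for each pair of singular indices. Then, uniformly,
\[
 \E e^{\sum_jn_j\Lambda_j}=\prod_j\E e^{n_j\Lambda_j}\prod_{i<j}D_{ij}^{-bn_in_j}\,[1+O(N^{-c})].
\]
\end{proposition}

Together with Proposition~\ref{prop:one}, this proves Theorem~\ref{thm:FH}. By \eqref{eq:Dsize}, every pair satisfies $D_{ij}\gtrsim N^{-1+\varepsilon}$. The proof occupies the rest of this section.

\subsection{Regularization and interpolation}

Let $\eta_0\le N^{-3}$, and let $\E'$ average over an independent copy $X'$ of $X$. We claim that
\begin{equation}\label{eq:sand}
 L_0(Y)\le L_{\eta_0}(Y)\le\E'L_0(Y+\sqrt{\eta_0}X')+CN^2\eta_0 .
\end{equation}
We may take $Y$ diagonal with entries $s_a\ge0$. By plurisubharmonicity and circular symmetry, deleting the off-diagonal part of $X'$ does not increase the expectation. What remains is at least $\sum_{a=1}^N\log\max(s_a^2,c\eta_0/N)$. This is at least $L_{\eta_0}(Y)-CN^2\eta_0$, proving the claim.

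Adding an independent multiple of $X'$ only rescales the ensemble. Thus \eqref{eq:sand}, Jensen's inequality, and Proposition~\ref{prop:one} give, for bounded $n\ge0$,
\begin{equation}\label{eq:apriori}
 \E(L_{\eta_0}-L_0)\lesssim N^2\eta_0,\qquad \E e^{n(L_{\eta_0}-\E L_0)}\le N^C .
\end{equation}
Here $C$ does not depend on $\eta_0$. The second bound persists if the variance of $X$ is increased by a factor $1+O(1/N)$, with the same centring.

Let $F=e^{\sum n_j\Lambda_j}$, with $L_0$ replaced by $L_{\eta_0}$ at the singular indices. H\"older's inequality, \eqref{eq:apriori}, and Lemma~\ref{lem:reg} bound $\|F\|_{L^2}$ from above. Jensen's inequality bounds $\E F$ from below. For any correlation matrix,
\begin{equation}\label{eq:tilt}
 \|F\|_{L^2}\le N^Ce^{\sum n_j\E\Lambda_j}\le N^C\,\E F .
\end{equation}
By Cauchy--Schwarz, the replacement of $L_0$ changes $\E F$ by a relative amount $O(N^C(N^2\eta_0)^{1/2})$. We fix $\eta_0$ to be a sufficiently large negative power of $N$ and keep the replacement from now on. By \eqref{eq:tilt}, negligible events remain negligible after tilting by $F$.

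Let $X_j^t=\sqrt t\,X_j+\sqrt{1-t}\,X_j'$, where the $X_j'$ are independent copies, independent of the family. Write $Z(t)=\E F(X^t)$, and let $\E_t$ be the corresponding tilted expectation. Let $Q_j$ be evaluated at $\eta_0$ for singular $j$ and at $\eta_j$ for smooth $j$. Gaussian integration by parts gives
\begin{equation}\label{eq:interp}
 \frac{\mathrm d}{\mathrm dt}\log Z(t)=2b\sum_{i<j}n_in_j\Re\bigl(\alpha_{ij}\E_t\av{Q_iQ_j^\dagger}\bigr)+O(N^{-1}).
\end{equation}
The error comes from the factors $\varphi'$, which equal one outside a negligible event. Since $Z(0)=\prod_j\E e^{n_j\Lambda_j}$, it suffices to integrate \eqref{eq:interp} one pair at a time. Fix $i,j$ and rotate so that $\alpha=\alpha_{ij}\ge0$. Let $D_t\asymp D_{ij}+1-t$ denote $D_{ij}$ with correlation $t\alpha$.

\subsection{The smallest singular value under the tilt}

Put $\delta=\varepsilon/100$ and $\eta=N^{-1+\delta}$. For singular $i$, let $\widehat Q_i$ denote $Q$ evaluated at $\eta$, and let $\Xi_i=1+\eta\|Q_i\|$. For smooth $i$, put $\widehat Q_i=Q_i$ and $\Xi_i=1$. Let $G_i$ be evaluated at the same parameter as $\widehat Q_i$.

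Suppose that $B_i=Y_i^\dagger g_i(Y_iY_i^\dagger)$ satisfies $|sg_i(s^2)|\le\kappa_i(s^2+\hat\eta_i^2)^{-1/2}$ at all singular values $s$ of $Y_i$, where $\hat\eta_i$ is that parameter. Then $B_i=\widetilde R_i^{1/4}O_iR_i^{1/4}$ with $\|O_i\|\le\kappa_i$. For two such matrices, Cauchy--Schwarz and Proposition~\ref{prop:ll}(b) give
\begin{equation}\label{eq:CS}
 |\av{B_iB_j^\dagger}|\le\kappa_i\kappa_j\av{|G_i||G_j|},\qquad\av{|G_i||G_j|}\prec D_t^{-1}.
\end{equation}
We can take $\kappa_i=\Xi_i$ both for $B_i=Q_i$ and for $B_i=\widehat Q_i$.

\begin{lemma}\label{lem:weg}
With $\sigma^2=\min(1-t,1/N)$, we have
\[
 n_i^2\,\E_t\Xi_i^2\lesssim\frac{N^{2\delta}\log N}{N\sigma^2}.
\]
\end{lemma}

\begin{proof}
Only singular $i$ needs proof. Write $X_i^t=A+\sigma X''$, with $X''$ independent of $A$ and of the other matrices. Let $\Phi(\zeta)$ be $\E F$ with $\sigma$ replaced by $\zeta\in\C$ in this one place. Since $n_iL_{\eta_0}$ is plurisubharmonic, $\log\Phi$ is subharmonic. It is also radial, hence convex in $\log|\zeta|$. By \eqref{eq:apriori} and the argument for \eqref{eq:tilt},
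\[
 \sigma\,\partial_\sigma\log\Phi(\sigma)\le\log\Phi(e\sigma)-\log\Phi(\sigma)\lesssim\log N .
\]
The Laplacian of $L_{\eta_0}$ is nonnegative, so the heat equation gives
\[
 \partial_{\sigma^2}\log\Phi\ge bn_i^2\,\E_t\av{Q_iQ_i^\dagger}.
\]
Now use $\|Q_i\|^2\le M\av{Q_iQ_i^\dagger}$.
\end{proof}

This disposes of the interval $t\ge t_1:=1-N^{-1+\varepsilon/2}$. The part $1-t\le\eta_0^3$ contributes $O(\eta_0)$, because $\|Q_i\|\le1/\eta_0$. On the rest we use \eqref{eq:CS}, Lemma~\ref{lem:weg}, and Cauchy--Schwarz. Altogether,
\begin{equation}\label{eq:window}
 \int_{t_1}^1|n_in_j|\,\E_t|\av{Q_iQ_j^\dagger}|\dd t\lesssim\frac{N^{3\delta}N^{-1+\varepsilon/2}}{D_{ij}}+\eta_0\lesssim N^{-\varepsilon/4}.
\end{equation}

\subsection{Averaging over a Hamiltonian flow}

\begin{lemma}\label{lem:phase}
Let $t\le t_1$, let $i$ be singular, and let $B$ be $Q_j$ or $\widehat Q_j$. Then
\[
 |n_in_j|\,\bigl|\E_t\av{(Q_i-\widehat Q_i)B^\dagger}\bigr|\lesssim N^{-c}D_t^{-1}.
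\]
\end{lemma}

\begin{proof}
Write $Y=X_i^t-z_i$ and $\tilde\eta=N^{-5/9}$. Consider the vector field
\[
 V=\mathrm i\,\psi(YY^\dagger)Y,\qquad
 \psi(s^2)=\frac{\eta^2}{s^2+\eta^2}\,\frac{\tilde\eta^2}{s^2+\tilde\eta^2}.
\]
It is a real multiple of $\mathrm i$ times the gradient of $L_\eta-L_{\tilde\eta}$. Hence it is tangent to $\cM$ and Hamiltonian, and it preserves Lebesgue measure. Its flow is $Y\mapsto e^{\mathrm i\phi\psi(YY^\dagger)}Y$, which fixes $YY^\dagger$.

Move $X_i^t$ by this flow, and keep the other matrices fixed. Then $F$ and $B$ do not change, while $Q_i$ has derivative $-\mathrm iQ_i\psi$. For $t<1$ the matrices have a smooth joint density. Let $\omega$ be the derivative of its logarithm along $V$. Integration by parts gives
\begin{equation}\label{eq:ibp}
 \mathrm i\,\E_t\av{Q_i\psi B^\dagger}=\E_t\bigl[\omega\av{Q_iB^\dagger}\bigr].
\end{equation}
Split $\omega=\omega_0+\omega_1$, according to the marginal density of $X_i^t$ and the conditional density of the other matrices.

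First, $\omega_0=-2\theta N\Re(V,Y+z_i)$. Since $(V,Y)$ is purely imaginary, $|\omega_0|\lesssim N|\Tr V|$. Write $Y=\sum_as_a\mathbf u_a\mathbf v_a^\dagger$ for the singular value decomposition. With $R,\widetilde R$ evaluated at $\tilde\eta$, Proposition~\ref{prop:ll}(c) gives
\[
 \max_a\frac{|\mathbf v_a^\dagger\mathbf u_a|}{s_a^2+\tilde\eta^2}\le(\Tr R\widetilde R)^{1/2}\prec\frac{\sqrt N}{\tilde\eta}.
\]
Also $\sum_as_a/(s_a^2+\eta^2)\prec N$, by part (a) on dyadic scales. Since $\Tr V=\mathrm i\sum_a\psi(s_a^2)s_a\mathbf v_a^\dagger\mathbf u_a$, it follows that
\[
 \omega_0\prec N^{5/2}\eta^2\tilde\eta=N^{2\delta-1/18}.
\]

Second, condition on $X_i^t$. This fixes $V$. The other matrices are then Gaussian, with means $t\alpha_{li}X_i^t$. Their covariance matrix, in units of $1/(\theta N)$, is a Schur complement of $t(\alpha_{ll'})+(1-t)\mathbf 1$, and is therefore at least $(1-t)\mathbf 1$. Thus $\omega_1$ is conditionally a centred Gaussian variable, with variance $O(N\|V\|_\HS^2/(1-t))$. We have $\|V\|_\HS^2\le M\eta^3q$, and so
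\[
 \omega_1\prec\Bigl(\frac{N^2\eta^3}{1-t}\Bigr)^{1/2}\le N^{3\delta/2-\varepsilon/4}.
\]

The moments of $\omega$ are polynomially bounded, so exceptional events can be discarded by \eqref{eq:tilt}. Apply \eqref{eq:CS} and Lemma~\ref{lem:weg}, with $\sigma^2=1/N$. After multiplication by $|n_in_j|$, the right side of \eqref{eq:ibp} is at most
\[
 CN^{3\delta}\bigl(N^{2\delta-1/18}+N^{3\delta/2-\varepsilon/4}\bigr)D_t^{-1}\lesssim N^{-c}D_t^{-1}.
\]
Finally,
\[
 Q_i-\widehat Q_i=Q_i\,\frac{\eta^2-\eta_0^2}{YY^\dagger+\eta^2}.
\]
The last factor differs from $\psi$ by at most $\eta^2/\tilde\eta^2+\eta_0^2/\eta^2\lesssim N^{-4/5}$ in norm. One more use of \eqref{eq:CS} and Lemma~\ref{lem:weg} proves the lemma.
\end{proof}

For $t\le t_1$, apply Lemma~\ref{lem:phase} to each singular index of the pair in turn. This replaces $\av{Q_iQ_j^\dagger}$ in \eqref{eq:interp} by $\av{\widehat Q_i\widehat Q_j^\dagger}$. Proposition~\ref{prop:ll}(b) and \eqref{eq:tilt} then show that the pair contributes
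\[
 -bn_in_j\,\partial_t\log\widehat D_t+O(N^{-c}D_t^{-1}),
\]
where $\widehat D_t$ is $D_t$ with $\eta$ in place of zero at the singular indices. We have $\int_0^1D_t^{-1}\dd t\lesssim\log N$ and $\widehat D_0=1$. Smoothness of \eqref{eq:Deta} gives $\widehat D_{t_1}=D_{ij}[1+O(N^{-\varepsilon/2})]$. Integrating and adding \eqref{eq:window} proves Proposition~\ref{prop:fact}, and hence Theorem~\ref{thm:FH}.

\section{From joint moments to fluctuations and extreme values}

\subsection{Cumulants and linear statistics}

\begin{proof}[Proof of Corollary~\ref{cor:clt}]
Let $W_j$ be the centred logarithms, and put $\mathcal F(n)=\log\E e^{\sum n_jW_j}$. Take $\varsigma=N^{-c'}$ with $c'>0$ small. On the cube $[0,\varsigma]^k$ the tilted density has bounded $L^2$ norm, by H\"older's inequality and $\E e^{W_j}\le N^C$. By \eqref{eq:mean}, the derivatives of $\mathcal F$ of order $k+1$ are $O(\log^{k+1}N)$ there.

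The mixed difference quotient of $\mathcal F$ over the vertices of this cube therefore equals the joint cumulant, up to $O(\varsigma\log^{k+1}N)$. For $k\ge2$ the one-point factors of \eqref{eq:FH} cancel from this quotient, and so do the pair factors if $k\ge3$. The error in \eqref{eq:FH} contributes $O(N^{-c}\varsigma^{-k})$. This proves (a).

For (b), write
\[
 S(f,\tau)=\frac1{4\pi}\int\Delta f(\omega)\,L_0(z_0+N^{-\gamma}\omega,N^{-2\gamma}\tau)\dd^2\omega
\]
and expand the cumulants by multilinearity. Choose $\varepsilon<1-2\gamma$. The tuples which violate the separation condition have measure $O(N^{-c})$, and on them the cumulants are at most a power of $\log N$ by \eqref{eq:mean}. Part (a) applies to all other tuples. Thus cumulants of order at least three vanish in the limit. Since $\int\Delta f=0$, we may replace $D$ by $N^{2\gamma}D$ in the covariance. This converges to $|\omega-\omega'|^2+\chi_0|\tau-\tau'|$, and \eqref{eq:Dsize} justifies dominated convergence.
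\end{proof}

\subsection{Multiplicative chaos}

\begin{proof}[Proof of Theorem~\ref{thm:gmc}]
We use the barrier method of \cite{Ber}. Since $bn^2/2<d$, we can choose $\lambda\in(n,2n)$ such that
\[
 \varrho:=b\bigl(n^2-\tfrac12(2n-\lambda)^2\bigr)<d .
\]
Then choose $\varepsilon$ with $\varepsilon bn^2<(1-\varepsilon)(d-\varrho)$. A \emph{scale} is a number $e^{-j}$ with $j\in\mathbb N$. Let $\eta_N$ be the smallest scale above $N^{-1+\varepsilon}$.

Proposition~\ref{prop:fact} and Lemma~\ref{lem:reg} describe the exponential moments of the fields $h_\eta(p)$, also after tilting by separated singular factors. Up to a factor $1+o(1)$, they are those of a Gaussian family $\mathfrak h_\eta(p)$ with covariance $-b\log D$, with $D$ as in \eqref{eq:Deta}. By \eqref{eq:Dsize} this covariance equals
\[
 -b\log\bigl(D(p,p')+\eta+\eta'\bigr)+O(1).
\]

Let $\zeta$ be zero or a fixed scale. Define $\rho^\zeta(p)=e^{n\Lambda}/\E e^{n\Lambda}$, where $\Lambda=L_0(p)$ if $\zeta=0$ and $\Lambda=h_\zeta(p)$ otherwise. Given a scale $\eta_*\ge\zeta$, let $\tilde\rho^\zeta(p)$ be $\rho^\zeta(p)$ times the indicator of the event
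\[
 h_\eta(p)\le\lambda b\log(1/\eta)\quad\text{for all scales }\eta\in[\max(\zeta,\eta_N),\eta_*].
\]
Under the tilt $\rho^\zeta(p)$, Chernoff's bound with exponent $\lambda-n$ shows that the condition at scale $\eta$ fails with probability $O(\eta^{b(\lambda-n)^2/2})$. Hence
\begin{equation}\label{eq:first}
 \E(\rho^\zeta-\tilde\rho^\zeta)\lesssim\eta_*^c .
\end{equation}

\emph{Close pairs.} Let $\eta_\circ\le\eta_*$ be a scale, and suppose $D(p,p'),\zeta,\zeta'\le\eta_\circ$. Let $\eta$ be the smallest scale which is at least $\max(D(p,p'),\zeta,\zeta',\eta_N)$. Bound the indicator at $p$ by
\[
 \exp\bigl\{-(2n-\lambda)\bigl[h_\eta(p)-\lambda b\log(1/\eta)\bigr]\bigr\}.
\]
Proposition~\ref{prop:fact} gives $\E\tilde\rho^\zeta(p)\tilde\rho^{\zeta'}(p')\lesssim\eta^{-\varrho}$, unless $\zeta=\zeta'=0$ and $D(p,p')<\eta_N$.

In the remaining case use Cauchy--Schwarz. We have $\E\rho^0(p)^2\asymp N^{bn^2}$. The same bound on the indicator, with a single singular exponent $2n$, gives $\E\tilde\rho^0(p)^2\lesssim N^{\varepsilon bn^2}\eta_N^{-\varrho}$. By \eqref{eq:frost} and the choice of $\varepsilon$,
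\begin{equation}\label{eq:close}
 \iint_{D\le\eta_\circ}\E\tilde\rho^\zeta(p)\tilde\rho^{\zeta'}(p')\dd\nu\dd\nu\lesssim\eta_\circ^{d-\varrho}+o(1).
\end{equation}

\emph{Distant pairs.} For $D(p,p')>\eta_\circ$, the expectation $\E\tilde\rho^\zeta(p)\tilde\rho^{\zeta'}(p')$ is a bounded two-point factor times the tilted probability of the two barriers. By Chernoff's bound, dropping all conditions below a scale $\eta_{**}$ changes it by at most $C(\eta_\circ)\eta_{**}^c$. The finitely many remaining variables converge in law to a Gaussian vector, since their moment generating functions converge. The mean of this vector and the two-point factor are continuous as $\zeta,\zeta'\to0$, and the boundary of the barrier event has Gaussian measure zero.

Let $f$ be continuous, and expand the square below into four terms. Their distant parts cancel as $N\to\infty$, $\zeta\to0$, and $\eta_{**}\to0$, in this order. Their close parts are bounded by \eqref{eq:close}, in which we finally let $\eta_\circ\to0$. Therefore
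\[
 \lim_{\zeta\to0}\limsup_{N\to\infty}\E\Bigl(\int f(\tilde\rho^0-\tilde\rho^\zeta)\dd\nu\Bigr)^2=0 .
\]
Using \eqref{eq:first} and letting $\eta_*\to0$, we conclude that
\begin{equation}\label{eq:L1}
 \lim_{\zeta\to0}\limsup_{N\to\infty}\E\Bigl|\int f(\rho^0-\rho^\zeta)\dd\nu\Bigr|=0 .
\end{equation}

\emph{Identification of the limit.} For fixed $\zeta>0$, the finite-dimensional laws of $\rho^\zeta$ converge, and its second moments converge uniformly to a continuous function. Approximation by Riemann sums shows that $\int f\rho^\zeta\dd\nu$ converges in law to $\int f\dd\mu_\zeta$, where
\[
 \mu_\zeta=e^{n\mathfrak h_\zeta-\frac12n^2\E\mathfrak h_\zeta^2}\,\nu .
\]

We use Shamov's approximation theorem \cite{Sha} in the following form. Let $\mathfrak h_\zeta$ and $\mathfrak h$ be jointly Gaussian, with covariance kernels in $L^2(\nu\otimes\nu)$. Assume that the kernel of $\mathfrak h_\zeta-\mathfrak h$ tends to zero in that space, that the kernel of $\mathfrak h_\zeta$ tends to that of $\mathfrak h$ in measure, and that the total masses of $\mu_\zeta$ are uniformly integrable. Then the chaos $\mu$ of $n\mathfrak h$ exists, and $\int f\dd\mu_\zeta\to\int f\dd\mu$ in $L^1$.

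Our kernels converge in $L^2(\nu\otimes\nu)$ as $\eta,\eta'\to0$, by \eqref{eq:frost} and dominated convergence. This defines $\mathfrak h$ and verifies the first two assumptions. The bounds \eqref{eq:first} and \eqref{eq:close} hold for the Gaussian family by the same proof, and they give uniform integrability. Together with \eqref{eq:L1}, this shows that $\int f\rho^0\dd\nu\to\int f\dd\mu$ in law for every continuous $f$. The theorem follows, since $\mathcal E$ is compact.
\end{proof}

\subsection{The maximum and the freezing transition}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
Proposition~\ref{prop:one} gives $\E e^{nW}\asymp N^{n^2/\beta}$. Put $n_c=\sqrt{\beta d}$.

For the upper bound, apply the sub-mean inequality to $w\mapsto|P(w)e^{-N\bar z(w-z)}|^{2n}$:
\[
 |P(z)|^{2n}e^{-nN|z|^2}\lesssim N\int_{|w-z|\le N^{-1/2}}|P(w)|^{2n}e^{-nN|w|^2}\dd^2w .
\]
The process $e^{t/2}X(t)$ is a time-changed complex Brownian motion in $\cM$. Hence, for fixed $r_1\in(r_0,1)$,
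\[
 \int_{|w|\le r_1}|P(w;e^{t/2}X(t))|^{2n}e^{-nN|w|^2}\dd^2w
\]
is a submartingale. For $0\le t\le1/N$, the rescaling by $e^{t/2}$ changes the weighted polynomial only by a bounded factor and a displacement $O(1/N)$ of its argument. By Doob's inequality and \eqref{eq:mean}, the probability that $W>y\log N$ somewhere in this time window is $O(N^{1+n^2/\beta-ny})$. We need $N^{d-1}$ such windows. With $n=n_c$, the total probability tends to zero whenever $y>2\sqrt{d/\beta}$.

For the lower bound take $0<n<n_c$. The limiting chaos has positive total mass almost surely. Indeed, its vanishing is invariant under Cameron--Martin shifts, so it has probability zero or one, and the expected mass is positive. Theorem~\ref{thm:gmc} therefore gives
\[
 \frac{\log\int e^{nW}\dd\nu}{\log N}\to\frac{n^2}\beta .
\]
For $n<n'<n_c$ we have $(n'-n)\max W\ge\log\int e^{n'W}\dd\nu-\log\int e^{nW}\dd\nu$. Letting $n,n'\uparrow n_c$ yields $\max W\ge(2n_c/\beta-o(1))\log N$, which matches the upper bound.

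For $n\ge n_c$, convexity of $n\mapsto\log\int e^{nW}\dd\nu$ gives the lower bound by the tangent line at $n_c$. The upper bound follows from
\[
 \int e^{nW}\dd\nu\le e^{(n-n')\max W}\int e^{n'W}\dd\nu,\qquad n'\uparrow n_c .\qedhere
\]
\end{proof}

\section{Discussion}

The eigenvalues in classes $\AiD$ and $\AiiD$ do not form Coulomb gases. Nevertheless, by \eqref{eq:FH}, insertions of real charge interact through a pure pair potential once they are separated beyond the microscopic scale. The symmetry class enters through the coupling $2/\beta$ and through the self-energy of each insertion. This fixes the critical exponent $\sqrt{\beta d}$ and the height of the maximum.

We have not treated separations $D\asymp1/N$, where the power law in \eqref{eq:FH} crosses over to the functions studied in \cite{CXLR,Fyo}. The proof also leaves open negative exponents, the spectral edge, non-Gaussian entries, and the subleading terms of the maximum. The combination $N\chi^2$ in \eqref{eq:FH} indicates how the edge is approached. At $|z|=1$ the frozen region of the Jack walk disappears, while Proposition~\ref{prop:exact} remains exact.

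\appendix
\section{Evaluation of the constants}\label{app}

We need the asymptotics of
\[
 (\theta N)^{-nN}f_n(\ell(0))=(\theta N)^{-nN}\prod_{j=0}^{N-1}\frac{\Gamma(1+\theta j+n)}{\Gamma(1+\theta j)} .
\]
We use $\prod_{j=0}^{J-1}\Gamma(a+j)=\sG(a+J)/\sG(a)$ and the expansion, uniform for bounded $a$ and $n$,
\[
 \frac{\sG(y+a+n)}{\sG(y+a)}=(2\pi)^{n/2}\,y^{ny+n^2/2+n(a-1)}e^{-ny}\,[1+O(1/y)] .
\]
For $\beta=2$ this applies directly, with $y=N$ and $a=1$.

For $\beta=1$, separate even and odd $j$. For either parity of $N$ one obtains two such ratios, with $y=N/2$ and $a=1,\frac32$. They are multiplied by $\sG(\frac32)/(\sG(1+n)\sG(\frac32+n))$.

For $\beta=4$, the duplication formula gives
\[
 \frac{\Gamma(1+2j+n)}{\Gamma(1+2j)}=2^n\,\frac{\Gamma(j+\frac12+\frac n2)\,\Gamma(j+1+\frac n2)}{\Gamma(j+\frac12)\,\Gamma(j+1)} .
\]
This produces two ratios with $y=N$, shift $n/2$, and $a=\frac12,1$.

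In all three cases the result is
\[
 C_\beta(n)\,e^{-nN}N^{n^2/\beta+n(1/\beta-1/2)}\,[1+O(1/N)],
\]
with $C_\beta$ as in \eqref{eq:const}.

\end{document}
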